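\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\renewcommand{\div}{\operatorname{div}}

\title{\bf H\"older Continuous Solutions and an Onsager-type Theorem\\ for the $L^2$ Norm of Odd Active Scalars}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study $\pa_t\theta+u\cdot\na\theta=0$ on $\T^d$, where the divergence-free drift $u=T\theta$ is given by an odd multiplier of order $\delta\in(-1,1]$. Convex integration for such equations has so far stopped at the exponent $2\delta/3$, which for $\delta=0$ falls short of bounded functions. We pass this barrier for equations without a Hamiltonian. For $\delta=0$ and $d\ge3$, every real-analytic non-Hamiltonian odd multiplier admits nonzero H\"older continuous solutions with compact support in time. For $d=3$, any two smooth mean-zero states can be joined by a H\"older solution if and only if the multiplier is not Hamiltonian. We also reach the sharp Onsager exponent $(1+\delta)/3$ for the $L^2$ norm. This holds for generic odd multipliers in high dimension ($d\ge17$ if $\delta=0$), and for explicit ones in dimension $6$ if $\delta=0$ and in dimension $3$ if $\delta\ge1/2$. The proof uses nested waves that live much longer than the turnover time of the flow they correct.
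\end{abstract}

\noindent\textbf{Keywords:} Onsager-type conjecture, active scalar equations, odd multipliers, convex integration

\section{Introduction}
\subsection{The problem and main results}
On $\T^d=\R^d/(2\pi\Z)^d$ consider
\begin{equation}\label{ASE}
\pa_t\theta+u\cdot\na\theta=0,\qquad u=T\theta,\qquad \hat u(\xi)=i\,m(\xi)\hat\theta(\xi).
\end{equation}
The symbol belongs to the space $\mathcal M_\delta$ of smooth maps $m:\R^d\setminus\{0\}\to\R^d$ that are odd, homogeneous of degree $\delta\in(-1,1]$, and satisfy $\xi\cdot m(\xi)=0$. This space carries the topology of $C^\infty(S^{d-1})$. If $\theta\in C_t^0C_x^\alpha$ with $\alpha>\max\{0,\delta/2\}$, then $\theta u$ is a well-defined distribution, and weak solutions are understood accordingly. Two families of examples are relevant.

(1) We call $m$ \emph{Hamiltonian} if $m(\xi)=\bar m(\xi)\mathsf J\xi$, where $\mathsf J\ne0$ is a constant skew matrix and $\bar m$ is a smooth scalar function on $\R^d\setminus\{0\}$. Smooth solutions then conserve $\int\theta\,\bar m(-i\na)\theta$. In dimension two every odd symbol is of this type, including that of the surface quasi-geostrophic (SQG) equation.

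(2) For a symmetric matrix $\mathsf B$, let the drift be generated by the stress $\theta\mathsf B$:
\begin{equation}\label{mB}
u=\mathbb P\div(-\Delta)^{\frac{\delta-1}2}(\theta\mathsf B),\qquad m_{\mathsf B}(\xi)=|\xi|^{\delta-1}\Big(\mathsf B\xi-\frac{\xi\cdot\mathsf B\xi}{|\xi|^2}\xi\Big).
\end{equation}
Here $\mathbb P$ is the Leray projection. The case $\delta=1$ is Darcy's law.

For every $m$, smooth solutions conserve $\|\theta\|_{L^2}$. Throughout the paper we set
\[
\beta=\frac{1+\delta}3 .
\]
The Onsager-type problem for this conservation law is to decide for which $m$ the following holds.

\begin{conj}\label{conj}
\emph{(1) Rigid part.} Weak solutions in $C^0_tC^\alpha_x$ with $\alpha>\beta$ conserve the $L^2$ norm.

\emph{(2) Flexible part.} For every $\alpha<\beta$, some weak solution in $C^0_tC^\alpha_x$ does not.
\end{conj}

For SQG this is stated in \cite[Section 1]{IM}. The rigid part always holds, by the argument of \cite{CET}; see \cite{AW} and Appendix \ref{app}. We prove the flexible part, in a stronger form, for large classes of odd symbols.

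\begin{defn}
The symbol $m$ is \emph{$\alpha$-flexible} if, for all mean-zero $\theta^0,\theta^1\in C^\infty(\T^d)$ and all $t_*>0$, equation \eqref{ASE} has a weak solution $\theta\in C([0,t_*];C^\alpha)$ with $\theta(0)=\theta^0$ and $\theta(t_*)=\theta^1$.
\end{defn}

Going from $0$ to a nonzero state and back gives a nontrivial solution with compact support in time.

\begin{thm}\label{thm1}
The symbol $m\in\mathcal M_\delta$ is $\alpha$-flexible for every $\alpha<\frac{1+\delta}3$, and hence satisfies Conjecture \ref{conj}, in each of the following cases.
\begin{enumerate}
\item $d\ge d_0(\delta)$ and $m$ lies in a certain residual subset of $\mathcal M_\delta$. One can take $d_0(0)=17$.
\item $\delta=0$, $m=m_{\mathsf B}$, and $\mathsf B$ has at least six distinct eigenvalues.
\item $\frac12\le\delta\le1$, $m=m_{\mathsf B}$, and $\mathsf B$ has at least three distinct eigenvalues.
\end{enumerate}
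\end{thm}

With a smaller exponent we can treat every dimension $d\ge3$ and identify the obstruction.

\begin{thm}\label{thm2}
Let $\delta=0$, $d\ge3$ and $0<\alpha<\frac1{16}$.
\begin{enumerate}
\item If $m$ is real-analytic and not Hamiltonian, then \eqref{ASE} has a nonzero weak solution in $C^0_tC^\alpha_x$ with compact support in time.
\item If $d=3$ and $m$ is real-analytic, then $m$ is $\alpha$-flexible if and only if it is not Hamiltonian, that is, if and only if its values do not lie in a fixed plane.
\item The $\alpha$-flexible symbols contain an open dense subset of $\mathcal M_0$.
\end{enumerate}
\end{thm}

\subsection{Comments on previous related works, difficulties, and new ideas}
Isett and Vicol \cite{IV} constructed $C^{1/9-}$ solutions for two-dimensional zero-order multipliers that are \emph{not} odd. For odd multipliers they proved that weak limits of bounded solutions are solutions, in every dimension. This rules out the usual $h$-principle, and it has been regarded as an obstruction to convex integration; see \cite[Section 1]{IM}.

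Later constructions for odd symbols worked below $L^\infty$. For SQG they begin with \cite{BSV,IM} and reach $C^{0-}$ in \cite{DGR,IL}. Zhao \cite{Z} reached $C^{\frac{2\delta}3-}$ for general two-dimensional odd symbols with $-1\le\delta\le0$, and raised the case of higher dimensions. For SQG there are also recent constructions in $L^{4/3+}$ \cite{BJN} and in $L^p$, $p<3$ \cite{H}. We know of no earlier construction of a continuous solution that fails to conserve the $L^2$ norm for an unforced zero-order equation with odd symbol.

There are three difficulties, which we describe for $\delta=0$.
\begin{enumerate}
\item \emph{Weak feedback.} Let the $j$-th wave have frequency $\la_j$ and amplitude $a_j=\la_j^{-\alpha}$, with $\la_{j+1}=K\la_j$, and let it be switched on and off at rate $\mu_j$. Because $m$ is odd, wave $j+1$ exerts on wave $j$ only a force of size $a_{j+1}^2\la_j^2/\la_{j+1}$. Equating this to $a_j\mu_j$ gives $\mu_{j+1}=K^{-3\alpha}a_j\la_j$. The usual schemes need $\mu_{j+1}\ge a_j\la_j$ to prevent wave $j$ from shearing wave $j+1$, so they stop at $\alpha=0$.

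We choose the direction of wave $j+1$ orthogonal to the velocity of wave $j$. It can then live up to $K$ times longer. For a Hamiltonian symbol, orthogonality to a nonzero velocity also cancels the force. For other symbols it need not.

\item \emph{Accuracy.} Over such long times, small corrections to the velocities of several earlier waves matter. For Theorem \ref{thm1} we impose finitely many orthogonality relations to high order and solve them with the Borsuk--Ulam theorem. For Theorem \ref{thm2} we instead take as phase a first integral of the actual velocity direction of the preceding wave.

\item \emph{Back-reaction.} The correctors of one wave create errors at lower frequencies that later waves are too weak to cancel. We therefore construct a whole nested family of waves at once, as an approximate fixed point of a polynomial map.
\end{enumerate}

Several tools come from earlier work. The microlocal expansion and the cancellation of self-interference are from \cite{IV}, and the double-divergence form is from \cite{IM}. Bilinear estimates like Lemma \ref{slow}(iii) appear in \cite{DGR,Z}. Separating directions in time at the cost of a temporal corrector is due to \cite{CL,GR}. Absorbing errors to high order by iteration goes back to K\"all\'en \cite{K}.

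\subsection{Further remarks}
Our method does not apply to Hamiltonian symbols, so it does not settle Conjecture \ref{conj} for SQG. We do not claim that the exponent $1/16$ or the dimensions in Theorem \ref{thm1} are optimal. There is no conflict with the weak rigidity theorem of \cite{IV}. Our results show that a weakly closed set of bounded solutions can still join any two smooth states.

\subsection{Notations}
All homogeneous multipliers, including $\Delta^{-1}$, annihilate constants. We write $\|\cdot\|_0$ for the supremum norm in space and time, and $[\cdot]_\omega$ for the spatial H\"older or Lipschitz seminorm, uniformly in time. We set
\[
\omega=\min\{1,1+\delta\},\qquad \mathcal F(\theta)=\pa_t\theta+T\theta\cdot\na\theta,\qquad Q_\xi(\eta)=\eta\cdot(\eta\cdot\na)m(\xi).
\]
Note that $\beta<\omega$. For a matrix field $\Sigma$ we write $\na^2:\Sigma=\div\div\Sigma$. When a large frequency $\La$ is present, $X\lesssim Y$ means $X\le C(\log\La)^CY$ with $C$ independent of $\La$.

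\section{Inductive bounds and the proof of the main theorems}
\subsection{Two conditions on the multiplier}
A set $\Xi\subset S^{d-1}$ is \emph{elliptic} if for each $\eta\ne0$ there is $\xi\in\Xi$ with $Q_\xi(\eta)\neq0$. By compactness, an elliptic set has a finite elliptic subset.

A \emph{pair} consists of unit vectors $\xi_1,\xi_2$ with
\[
m(\xi_1)\ne0,\qquad m(\xi_1)\cdot\xi_2=0,\qquad Q_{\xi_2}(\xi_1)\ne0 .
\]
Let $N=2-\beta$, and let $s_0\ge0$ be the least integer with $2\beta(s_0+1)\ge N$. Put $p=N+s_0(1-2\beta)_+$ and
\[
H_s=\begin{cases}N+(1-\beta)s,&s\le0,\\ N+(1-2\beta)s,&0<s\le s_0,\\ p+N-2\beta s,&s>s_0.\end{cases}
\]
Then $H_s\le p$ for all $s$, $H_s\le1$ for $s<0$, and only finitely many $H_s$ are positive. For $\delta=0$ we have $s_0=2$, and the positive values are
\begin{equation}\label{table}
(H_{-2},H_{-1},\dots,H_5)=\big(\tfrac13,\,1,\,\tfrac53,\,2,\,\tfrac73,\,2,\,\tfrac43,\,\tfrac23\big).
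\end{equation}
A \emph{chain} of length $J$ consists of unit vectors $\xi_1,\dots,\xi_J$ such that $Q_{\xi_{j+1}}(\xi_j)\ne0$ for $j<J$ and, for all $i,l$,
\begin{equation}\label{chain}
\xi_l\cdot m\Big(\xi_i+\sum_{s=1}^{i-1}\varepsilon^st_s\xi_{i-s}\Big)=O(\varepsilon^{H_{l-i}})\quad\text{as }\varepsilon\downarrow0,\text{ locally uniformly in }(t_s).
\end{equation}
We consider two conditions.
\begin{itemize}
\item[(P)] $\delta=0$, and the first entries of pairs form an elliptic set.
\item[(C)] For every $J$, the first entries of chains of length $J$ form an elliptic set.
\end{itemize}

\begin{thm}\label{thm3}
Under \emph{(P)}, $m$ is $\alpha$-flexible for all $\alpha<1/16$. Under \emph{(C)}, it is $\alpha$-flexible for all $\alpha<\beta$.
\end{thm}

\subsection{Inductive bounds}\label{param}
We may assume $\alpha>\max\{0,\delta/2\}$. For a large frequency $\La$ and positive exponents $\alpha_0,\kappa,\epsilon$, set
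\[
A=\La^{-\alpha_0},\qquad S=A\La^{1+\delta},\qquad K=\La^\kappa,\qquad M=K^\epsilon .
\]
One step of the iteration adds $J$ waves with frequencies $\la_j$, amplitudes $a_j$ and temporal frequencies $\mu_j$. Write
\[
\la_0=\La,\quad\mu_0=S,\quad S_j=a_j\la_j^{1+\delta},\quad E_j=a_j^2\la_j^{\delta-1},\quad \La_+=M\la_J,\quad R(\La)=E_1/M.
\]

\emph{Case} (P). Take $J=2$ and $\alpha_0=\frac{1-3\epsilon}{16+4\epsilon}$, with $\epsilon<\frac1{10}$ so small that $\alpha_0>\alpha$. Set
\begin{equation}\label{parP}
(\la_1,a_1,\mu_1)=(K^9\La,\ A,\ M^2S),\qquad(\la_2,a_2,\mu_2)=(K^{16}M^3\La,\ K^{-1}M^3A,\ K^6MS).
\end{equation}

\emph{Case} (C). Fix $\alpha<\alpha_0<\beta'<\beta$. Then choose $\epsilon\le\beta-\beta'$ small, $j_0$ large and $J$ large, in this order. Set $\rho=K^{-p}$ and
\[
\la_j=K^{j_0+j}\La,\qquad a_j=K^{-\beta'j}A,\qquad\mu_j=M^{-1}K^{-(1-\delta+2\beta')}S_j\qquad(1\le j\le J).
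\]
Since $N=1-\delta+2\beta$, these choices give
\begin{equation}\label{parC}
K^{-N}S_j\le\frac{\mu_j}M,\quad S_{j+1}\ge K^{2\beta}S_j,\quad K^{-j_0}\le\rho\le K^{-N}\le M^{-2},\quad S\le\frac{\rho\mu_1}M .
\end{equation}

In both cases, direct substitution shows that
\begin{gather}
\la_j\ge M^2\la_{j-1},\quad\mu_j\ge M^2\mu_{j-1},\quad E_{j+1}\le M^{-2}E_j,\quad a_j\le A,\quad\La^2E_1/\mu_1\le A,\label{p1}\\
a_j\mu_j=\la_j^2E_{j+1}/M\qquad(1\le j<J).\label{p2}
\end{gather}
Moreover,
\[
a_J\le\La_+^{-\alpha_0},\qquad a_J\mu_J\la_J^{-2}\le M^{-2}R(\La)(\La_+/\La)^{\delta-1-2\alpha_0}.
\]
In case (P) the first relation is an equality and the second reads $K^{-27}M^{-2}\le K^{-27}M^{-1}$. In case (C) we have $a_J\mu_J\la_J^{-2}=R(\La)K^{-(1-\delta+2\beta')J}$, so both hold for large $J$ because $\beta'>\alpha_0$.

We choose $\kappa$ last. As $\kappa\to0$ we have $\La_+=\La^{1+O(\kappa)}$ and $R(\La_+)=R(\La)(\La_+/\La)^{\delta-1-2\alpha_0}K^{-O(\kappa)}$. So for small $\kappa$ we obtain $\La_+\le\La^2$, $R(\La)\ge\La^{-5}$, $M\La_+^\alpha\le\La^{(\alpha+\alpha_0)/2}$, and
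\begin{equation}\label{p3}
A\La^\omega\le a_j\la_j^\omega\le M^{-\omega}\La_+^{\omega-\alpha_0},\qquad a_J\mu_J\la_J^{-2}\le M^{-1}R(\La_+).
\end{equation}

Let $\bar t$ be a positive integer. A real Lipschitz function $\theta$ on $\T^d\times[0,\bar t]$ satisfies the \emph{inductive bounds at frequency $\La$} if its spatial spectrum lies in $0<|\xi|\le\La/2$ and
\begin{equation}\label{ind}
[\theta]_\omega\le\La^{\omega-\alpha_0},\qquad \|r\|_0\le R(\La),\qquad\text{where } r=\Delta^{-1}\mathcal F(\theta).
\end{equation}

\begin{prop}\label{main}
Assume \emph{(P)} or \emph{(C)}. There is $\La_0$, independent of $\bar t$, with the following property. If $\theta$ satisfies the inductive bounds at some $\La\ge\La_0$, then there is $\theta_+$ satisfying them at $\La_+$, with both right-hand sides in \eqref{ind} halved. Moreover $\theta_+=\theta$ at $t=0$ and $t=\bar t$, and $\|\theta_+-\theta\|_0\le MA$.
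\end{prop}

\subsection{The proof of the main theorems}
\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\La_{q+1}=(\La_q)_+$, and let $\Pi_q$ be the Fourier projection onto $0<|\xi|\le\La_q/2$. For a large integer $\bar t$, put $\varepsilon=t_*/\bar t$ and
\[
\theta_*=\varepsilon\big((1-t/\bar t)\theta^0+(t/\bar t)\theta^1\big).
\]
If $\bar t$ is large, then $\theta_0=\Pi_0\theta_*$ satisfies the inductive bounds at $\La_0$. Also, for every $q$, the function $(\Pi_{q+1}-\Pi_q)\theta_*$ and its time derivative are bounded by $\La_q^{-100}$ in $C^3_x$. Define
\[
\theta_{q+1}=(\theta_q)_++(\Pi_{q+1}-\Pi_q)\theta_*.
\]
The last term is absorbed by the factor $\frac12$ in Proposition \ref{main}, so the inductive bounds persist. By Bernstein's inequality, $\|\theta_{q+1}-\theta_q\|_{C^0_tC^\alpha_x}\le C\La_q^{(\alpha-\alpha_0)/2}$. Hence $\theta_q$ converges in $C^0_tC^\alpha_x$. Since $R(\La_q)\to0$, the limit $\theta$ is a weak solution. It equals $\theta_*$ at both ends of the interval, so $\varepsilon^{-1}\theta(x,t/\varepsilon)$ is the required solution.
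\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Theorem \ref{thm1} follows from Theorem \ref{thm3} and Lemmas \ref{explicit} and \ref{generic} below. Parts 2 and 3 of Theorem \ref{thm2} follow from Theorem \ref{thm3}, Lemmas \ref{ham} and \ref{pairs}, and the conservation of the Hamiltonian (Appendix \ref{app}).

For part 1, take the integer matrix $\mathsf L$ from Lemma \ref{ham}. If $\vartheta$ solves the equation on $\T^3$ with symbol $\mathsf L^Tm(\mathsf L\xi)$, then $\vartheta(\mathsf L^Tx,t)$ solves \eqref{ASE}. Now apply part 2.
\end{proof}

\section{Classification of the multiplier and algebraic lemmas}
\begin{lem}\label{ham}
For $d=3$, $m$ is Hamiltonian if and only if its values lie in a plane. If $d\ge3$ and $m$ is real-analytic and not Hamiltonian, then there is an integer $d\times3$ matrix $\mathsf L$ of rank $3$ such that $\mathsf L^Tm(\mathsf L\xi)$ is not Hamiltonian.
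\end{lem}
\begin{proof}
We first note that $m$ is Hamiltonian as soon as $m(\xi)$ is a multiple of $\mathsf J\xi$ on a dense set, with $\mathsf J\neq0$ skew. Indeed, choose $a,b\in\R^d$ such that $\ell_a=a\cdot\mathsf J\xi$ and $\ell_b=b\cdot\mathsf J\xi$ are independent linear forms. Then $(a\cdot m)\ell_b=(b\cdot m)\ell_a$ everywhere. So $a\cdot m$ vanishes on $\{\ell_a=0\}$, and $\bar m=a\cdot m/\ell_a$ is smooth. The first claim follows, because skew $3\times3$ matrices are the maps $\xi\mapsto a\times\xi$.

Suppose that no $\mathsf L$ exists and that $m\not\equiv0$. Put $f(\xi,\eta)=m(\xi)\cdot\eta$. The identity
\[
f(\xi,\eta)f(\eta,\zeta)f(\zeta,\xi)=-f(\eta,\xi)f(\zeta,\eta)f(\xi,\zeta)
\]
holds for Hamiltonian symbols. It therefore holds for all rational triples, and by continuity for all triples. Fix $\zeta$ such that neither $f(\cdot,\zeta)$ nor $f(\zeta,\cdot)$ vanishes identically. By analyticity, both are nonzero on a dense open set. On that set, $\tilde m(\xi)=m(\xi)f(\zeta,\xi)/f(\xi,\zeta)$ satisfies
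\[
\tilde m(\xi)\cdot\eta=-\tilde m(\eta)\cdot\xi.
\]
Letting $\eta$ run through a basis shows that $\tilde m$ is linear, and it is skew. So $m$ is Hamiltonian.
\end{proof}

\begin{lem}\label{pairs}
Let $\delta=0$. For $d=3$, every real-analytic non-Hamiltonian symbol satisfies \emph{(P)}. For $d\ge3$, condition \emph{(P)} is open and dense in $\mathcal M_0$.
\end{lem}
\begin{proof}
If $\xi$ is not parallel to $\eta$, then $\eta\cdot m(\xi+s\eta)\to\eta\cdot m(\eta)=0$ as $s\to\infty$. Hence
\begin{equation}\label{line}
\eta\cdot m(\xi)=-\int_0^\infty Q_{\xi+s\eta}(\eta)\,ds.
\end{equation}
Let $m$ be analytic, with values spanning $\R^d$. By \eqref{line}, for each $\eta\ne0$ the function $\xi\mapsto Q_\xi(\eta)$ is nonzero on a dense set. First entries of pairs form an open set. Thus (P) holds as soon as one pair exists.

Suppose that $d=3$ and no pair exists. For $m(\xi)\ne0$, let $\mathcal P_\xi=m(\xi)^\perp$, a plane containing $\xi$. By \eqref{line}, $\xi\cdot m(\zeta)=0$ for $\zeta\in\mathcal P_\xi$. Since also $\zeta\cdot m(\zeta)=0$, the symbol is normal to $\mathcal P_\xi$ at every point of $\mathcal P_\xi$. So $m$ vanishes on the intersection of any two distinct planes of this form.

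Choose three such planes $\mathcal P_1=\mathcal P_{\xi_*},\mathcal P_2,\mathcal P_3$ with independent normals. By analyticity, each contains only finitely many lines of zeros of $m$. By continuity, for $\xi$ near $\xi_*$ the lines $\mathcal P_\xi\cap\mathcal P_2$ and $\mathcal P_\xi\cap\mathcal P_3$ do not depend on $\xi$. They span $\mathcal P_1$. Thus $\xi\in\mathcal P_\xi=\mathcal P_1$ for all $\xi$ near $\xi_*$, which is absurd.

A finite elliptic family of pairs persists under perturbation, so (P) is open. The symbols whose values span $\R^d$ and which have a pair form an open dense set. Indeed, to create a pair, take $m(\xi_1)\ne0$ and $\xi_2\perp\xi_1,m(\xi_1)$, and perturb $m$ near $\pm\xi_2$. Analytic symbols are dense in this open set and satisfy (P).
\end{proof}

\begin{lem}\label{explicit}
The symbols in parts 2 and 3 of Theorem \ref{thm1} satisfy \emph{(C)}.
\end{lem}
\begin{proof}
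Let $\mathbf e_k$ be an orthonormal eigenbasis of $\mathsf B$, with eigenvalues $\sigma_k$. Then
\[
\mathbf e_k\cdot m_{\mathsf B}(\xi)=|\xi|^{\delta-1}(\mathbf e_k\cdot\xi)\Big(\sigma_k-\frac{\xi\cdot\mathsf B\xi}{|\xi|^2}\Big),\qquad Q_{\mathbf e_i}(\eta)=\sum_k(\sigma_k-\sigma_i)(\mathbf e_k\cdot\eta)^2 .
\]
Let $\xi_j$ run cyclically through $n$ eigenvectors with distinct eigenvalues. Then $Q_{\xi_{j+1}}(\xi_j)\ne0$. The left side of \eqref{chain} is always $O(\varepsilon)$. It is $O(\varepsilon^2)$ for $l=i$, and $O(\varepsilon^{n-s})$ for $0<s=l-i<n$.

For $\delta=0$ and $n=6$ this suffices by \eqref{table}. For $\delta\ge\frac12$ we have $H_0,H_1\le2$ and $H_s\le1$ otherwise, so $n=3$ suffices. The cycle can start anywhere, and $Q_{\mathbf e_1}(\eta)-Q_{\mathbf e_2}(\eta)=(\sigma_2-\sigma_1)|\eta|^2$ gives ellipticity.
\end{proof}

\begin{lem}\label{generic}
There is $d_0(\delta)$, with $d_0(0)=17$, such that for $d\ge d_0(\delta)$ condition \emph{(C)} holds on a residual subset of $\mathcal M_\delta$.
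\end{lem}
\begin{proof}
Consider extending a chain $\xi_1,\dots,\xi_{j-1}$ by a vector $\xi_j$.

For $l=j>i$, condition \eqref{chain} holds if $\xi_j$ is orthogonal to the Taylor coefficients of weighted degree less than $H_{j-i}$. This gives at most $n_1=n_1(\delta)$ linear conditions. By \eqref{table}, $n_1(0)=2+4+2+2+1=11$.

For $i=j>l$, it suffices that $m(\xi_j)\perp\xi_{j-s}$ for $1\le s\le n_2$, where $n_2$ is the number of $s\ge1$ with $H_{-s}>0$. Thus $n_2(0)=2$. The case $i=l=j$ then follows: the identity $\xi\cdot m(\xi)=0$ makes the left side of \eqref{chain} $O(\varepsilon^2)$.

Put $d_0=n_1+2n_2+2$ and consider the following property.
\begin{itemize}
\item[(G)] For all orthogonal subspaces $Y,V$ of dimensions $n_2$ and $n_2+2$, and every unit $\eta\in Y$, there is a unit $\xi\in V$ with $m(\xi)\perp Y$ and $Q_\xi(\eta)\ne0$.
\end{itemize}
For $d\ge d_0$, property (G) shows that every chain can be extended and that the whole sphere is elliptic. So (G) implies (C).

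To see that (G) is residual, fix hyperplanes $Z_1,Z_2,\dots$, any $d$ of which intersect trivially. Suppose (G) fails for $(Y,V,\eta)$. For all but finitely many $i$, the unit sphere of $V\cap Z_i$ has dimension $n_2$. By the Borsuk--Ulam theorem, an odd continuous map $S^{n_2}\to\R^{n_2}$ has a zero. So this sphere contains a point $\zeta_i$ with
\begin{equation}\label{bad}
m(\zeta_i)\perp Y,\qquad Q_{\zeta_i}(\eta)=0.
\end{equation}
Infinitely many of the $\zeta_i$ are pairwise non-parallel.

Fix $n$ indices. The configurations $(Y,V,\eta,(\zeta_i))$ with $V\not\subset Z_i$ and pairwise non-parallel unit $\zeta_i\in V\cap Z_i$ form a manifold of dimension $C_d+nn_2$, where $C_d$ does not depend on $n$. At each configuration, \eqref{bad} consists of $n(n_2+1)$ linear conditions on $m$. They are independent, because $Y\perp\zeta_i$ and the first jets of $m$ at the $\zeta_i$ can be varied separately.

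Take $n>C_d$, and cover the manifold by countably many compact sets. For each compact set, the symbols satisfying \eqref{bad} somewhere on it form a closed set. Choose a finite-dimensional $\mathcal E\subset\mathcal M_\delta$ on which the conditions are independent near that compact set. For any $m_0$, the solutions of \eqref{bad} there, with $m\in m_0+\mathcal E$, form a manifold of dimension less than $\dim\mathcal E$. Its projection to $m_0+\mathcal E$ has measure zero. So each of these countably many closed sets is nowhere dense.
\end{proof}

\section{Multi-linear Fourier multiplier analysis}
From now on $\theta$ satisfies the inductive bounds at $\La$. We set $v=T\theta$ and $D=\pa_t+v\cdot\na$. All constants are uniform in $\La$, $\theta$ and $\bar t$.

\subsection{Slow functions}
A function $c(x,t)$ is \emph{slow of size $B$}, written $c=\OO(B)$, if $\|\na^kc\|_0\lesssim B\La^k$ for every $k$, with constants depending on $k$. No regularity in time is required. Put
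\[
\mathcal B(f,g)=\Delta^{-1}(Tf\cdot\na g+Tg\cdot\na f).
\]

\begin{lem}\label{slow}
Let $c=\OO(B)$.

\emph{(i)} We have $\na\theta=\OO(A\La)$, $\na v=\OO(S)$ and $r=\OO(E_1/M)$. A multiplier that is smooth off the origin and homogeneous of degree $s\ge0$ maps $c$ to $\OO(\La^sB)$.

\emph{(ii)} On an interval of length $\tau\le CM^{-2}S^{-1}$, let $\Phi$ solve $D\Phi=0$ with $\Phi=x$ initially. Then $\na\Phi-\mathrm{Id}=\OO(S\tau)$, and composition with $\Phi^{\pm1}$ preserves sizes. The solution of $Df=c$ with zero initial value is $\OO(\tau B)$. If $c=c(x)$ and $\mathsf Q$ is a multiplier of degree $0$, then $\mathsf Q(c\circ\Phi)-(\mathsf Qc)\circ\Phi=\OO(S\tau B)$.

\emph{(iii)} If $f=\theta$, or if $f=\Delta z$ with $z=\OO(A\La^{-2})$, then $\mathcal B(f,\Delta c)-Tf\cdot\na c=\OO(SB)$.
\end{lem}
\begin{proof}
The Littlewood--Paley blocks of a slow function decay rapidly beyond frequency $\La$. So dyadic sums cost only powers of $\log\La$. The block of $\theta$ at frequency $\nu$ is $\lesssim A(\La/\nu)^\omega$. This gives (i).

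The transport estimates in (ii) are standard. For a dyadic piece of $\mathsf Q$ with kernel $k$, incompressibility gives
\[
[v\cdot\na,k*]f(x)=\int\na k(x-y)\cdot(v(x)-v(y))f(y)\,dy,
\]
which is bounded by $C\|\na v\|_0\|f\|_0$. With Leibniz's rule this gives $D\mathsf Q(c\circ\Phi)=\OO(SB)$, and the last claim of (ii) follows.

In (iii), the blocks of $f$ obey the bound stated for $\theta$. Let $\zeta$ and $\eta$ be the frequencies of $f$ and $c$. The bilinear symbol is
\[
m(\zeta)\cdot\eta-\frac{|\eta|^2}{|\zeta+\eta|^2}\big(m(\zeta)\cdot\eta+m(\eta)\cdot\zeta\big).
\]
It is $O(|\zeta|^{1+\delta}+|\zeta||\eta|^\delta)$ for $|\zeta|\ll|\eta|$, and $O(|\zeta|^{1+\delta})$ for $|\eta|\ll|\zeta|$. Its derivatives obey the corresponding scale-invariant bounds, so the kernels of its dyadic pieces have the same bounds in $L^1$.

For $|\zeta|\approx|\eta|$, the bracket equals $(m(\zeta)+m(\eta))\cdot(\zeta+\eta)$. Since $m$ is odd, $m(\zeta)+m(\eta)=G(\zeta,\eta)(\zeta+\eta)$ for a smooth matrix symbol $G$ of order $\delta-1$. So this piece is a sum of smooth symbols of order $1+\delta$, followed by multipliers of degree $0$ in $\zeta+\eta$.

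In every case, for frequencies $\lesssim\La$, the symbol bound times $A(\La/|\zeta|)^\omega$ is $\lesssim S$. Summing the pieces and using Leibniz's rule proves (iii).
\end{proof}

\subsection{Expansions in several phases}
An \emph{expansion} is a trigonometric polynomial
\[
f=\sum_{n\in\Z^J}c_n(x,t)e^{in\cdot y}
\]
whose degree is bounded independently of $\La$. We write $f=\OO(B)$ if all $c_n=\OO(B)$. The \emph{band} of a term is the largest $j$ with $n_j\ne0$, and is $0$ if $n=0$. We denote the band-$j$ part of $f$ by $f^{(j)}$.

We will use real phases of the form $\varphi_j=\psi_j+\chi_j$. Here $\psi_j(x,t)$ takes values in $\R/2\pi\Z$ and has slow gradient, and $\chi_j$ is an expansion in $y_1,\dots,y_{j-1}$. An expansion becomes a function of $(x,t)$ by substituting $y_j=\varphi_j$ recursively. Accordingly, we define the gradient of expansions recursively by
\[
\na=\na_x+\sum_j(\na\varphi_j)\pa_{y_j}.
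\]
Its components are commuting derivations that preserve bands. The operator $D$, applied to an expansion, acts \emph{on the coefficients only}.

Assume that for some unit vectors $\xi_j$,
\begin{equation}\label{tilt}
\na\varphi_j=\la_j\xi_j+\OO(M^{-2}\la_j).
\end{equation}
By \eqref{p1}, for $f=\OO(B)$ of band $j\ge1$ we then have
\begin{equation}\label{grad}
\na f=\la_j\xi_j\pa_{y_j}f+\OO(M^{-2}\la_jB).
\end{equation}

Fix a large integer $L$. For a term $f=ce^{in\cdot y}$ of band $j\ge1$, put $\zeta=n_j\la_j\xi_j$ and $Z=-i\na-\zeta$, and define
\[
\tilde Tf=i\sum_{|\gamma|\le L}\frac{\pa^\gamma m(\zeta)}{\gamma!}Z^\gamma f .
\]
Extended linearly, $\tilde T$ preserves bands and supports of coefficients. Since $m$ is odd, it maps real expansions to real expansions.

A quantity is \emph{negligible} if it can be made smaller than any prescribed power of $\La^{-1}$ by taking $L$, and the number of iterations in Section \ref{end}, large but independent of $\La$.

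\begin{lem}\label{micro}
Let $f=ce^{in\cdot y}$ have band $j\ge1$, with $c=\OO(B)$ and $B\le\La^C$.

\emph{(i)} $\tilde Tf=\OO(\la_j^\delta B)$, and $\div\tilde Tf$ has negligible size. As functions, $Tf-\tilde Tf$ is negligible. The part of $f$ with spectrum outside $|\xi-\zeta|\le\la_j/M$ is smaller than every power of $\La^{-1}$.

\emph{(ii)} Let $\mathbf k=\zeta+\OO(M^{-2}\la_j)$ be a real slow vector field with $\sum_ln_l\na\varphi_l-\mathbf k=\OO(\vartheta\la_j)$, where $\vartheta\ge\La/\la_j$. Then $\tilde Tf=i\,m(\mathbf k)f+\OO(\vartheta\la_j^\delta B)$.
\end{lem}
\begin{proof}
By \eqref{grad}, each application of $Z$ costs a factor $M^{-2}\la_j$. This gives the size of $\tilde Tf$, and the spectral localization by integration by parts. On the ball $|\xi-\zeta|\le2\la_j/M$, the smoothly truncated Taylor remainder of $m$ has a kernel of $L^1$ norm $\lesssim M^{-L}\la_j^\delta$. This bounds $Tf-\tilde Tf$. If $\mathsf p$ is the Taylor polynomial of $m$, then $\xi\cdot\mathsf p(\xi)$ vanishes to order $L+1$ at $\zeta$. This bounds $\div\tilde Tf$.

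For (ii), we have $Zf=(\mathbf k-\zeta)f+\OO(\vartheta\la_jB)$, and $(\mathbf k-\zeta)c$ is again slow. By induction, $\tilde Tf=i\mathsf p(\mathbf k)f+\OO(\vartheta\la_j^\delta B)$. Finally, $\mathsf p(\mathbf k)-m(\mathbf k)=\OO(M^{-2L}\la_j^\delta)$.
\end{proof}

\begin{lem}\label{bimicro}
Let $W=2a\cos y_j+\OO(M^{-2}a_j)$ be real and of band $j$, where $a=\OO(a_j)$ is a real expansion in $y_1,\dots,y_{j-1}$. Up to a negligible expansion, the $y_j$-average of $\tilde TW\cdot\na W$ equals $\na^2:\Sigma$, where
\[
\Sigma=\la_j^{\delta-1}a^2\,\na m(\xi_j)+\OO(M^{-2}E_j).
\]
The expansion $\Sigma$ is real, is independent of $y_j$, and depends polynomially on $W$ and the $\chi_l$.
\end{lem}
\begin{proof}
Write $W=\sum_{n>0}(f_n+\bar f_n)$, where $f_n$ collects the terms with $n_j=n$. Up to the negligible divergence of $\tilde TW$, the average is the divergence of
\[
\sum_{n>0}\sum_{|\gamma|\le L}\frac{\pa^\gamma m(n\la_j\xi_j)}{\gamma!}\,i\big(\bar f_nZ^\gamma f_n-f_n\overline{Z^\gamma f_n}\big).
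\]
The term $\gamma=0$ vanishes. For the other terms use the identity $i(\bar gZ_kf-f\overline{Z_kg})=\pa_k(f\bar g)$. By telescoping, each bracket is a sum of first derivatives of products $Z^{\gamma'}f_n\overline{Z^{\gamma''}f_n}$ with $|\gamma'|+|\gamma''|=|\gamma|-1$. Taking real parts defines $\Sigma$. The terms with $n=|\gamma|=1$ give $\la_j^{\delta-1}|f_1|^2\na m(\xi_j)$, and all other terms are $\OO(M^{-2}E_j)$.
\end{proof}

\section{The Newton steps}
\subsection{Set up}
Choose pairs in case (P), or chains of length $J$ in case (C), whose first entries $\xi_1^k$, $1\le k\le k_0$, form an elliptic set. Repeating some of them, we may assume that $k_0$ is a power of $2$.

For $j\ge1$, let $\tau_j$ be the power of $2$ with $\frac12<\tau_j\mu_j\le1$, and let $\tau_0=2k_0\tau_1$. Divide $[0,\bar t]$ into \emph{$j$-slots} of length $\tau_j$. These partitions are nested. Label the $1$-slots inside each $0$-slot by $(k,\iota)$, with $\iota\in\{1,2\}$. On the slot $(k,\iota)$ we use the $k$-th pair or chain, denoted simply by $(\xi_j)$. Let $\Phi_j$ solve $D\Phi_j=0$, with $\Phi_j=x$ at the start of each $j$-slot.

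\emph{Cutoffs.} Fix $g\in C_c^\infty(0,1)$ with $\int g^2=1$, extended periodically. Fix smooth $h_1,h_2$ on $\R/2\pi\Z$, each supported in a proper arc, with $h_1^2+h_2^2=1$. For each $k$ choose a coordinate vector $\mathbf e^k$; in case (P) we require $\mathbf e^k\cdot m(\xi_1^k)\ne0$. On the slot $(k,\iota)$ set
\[
h(x)=h_\iota(\lceil\La\rceil\,\mathbf e^k\cdot x),\qquad g_1=g(t/\tau_1)\,h\circ\Phi_0,\qquad g_j=g(t/\tau_j)\quad(j\ge2).
\]

\emph{Slow phases.} Choose $\zeta_j\in\Z^d$ with $|\zeta_j-\la_j\xi_j|\le\sqrt d$. Set $\psi_j=\zeta_j\cdot\Phi_j$, except for $j=2$ in case (P).

In that exceptional case we proceed as follows. At the start of a $2$-slot, the vector field $Y=m(\na\psi_1)$ equals $m(\xi_1)+\OO(M^{-2})$. It is therefore uniformly transversal to the slabs, of width comparable to $\La^{-1}$, that contain the support of $h\circ\Phi_0$. Also $Y\cdot\zeta_2=\OO(M^{-2}\la_2)$, because $m(\xi_1)\cdot\xi_2=0$.

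Solve $Y\cdot\na f=-Y\cdot\zeta_2$ by characteristics in slightly larger slabs, with $f=0$ on their middle hypersurfaces, and cut $f$ off outside the original slabs. In the variable $\La x$ the characteristics cross a slab in bounded time, so $f=\OO(M^{-2}\la_2/\La)$. Set $\psi_2=(\zeta_2\cdot x+f)\circ\Phi_2$.

At the start of the slot, $m(\na\psi_1)\cdot\na\psi_2$ vanishes on the support of $h\circ\Phi_0$. Its $D$-derivative is $\OO(S\la_2)$. Hence
\begin{equation}\label{first}
m(\na\psi_1)\cdot\na\psi_2=\OO(S\tau_2\la_2)\quad\text{on the support of }h\circ\Phi_0 .
\end{equation}

In all cases $D\psi_j=0$ on each $j$-slot, and $\na\psi_j=\la_j\xi_j+\OO(M^{-2}\la_j)$. In case (C) the error here is $\OO(\rho\la_j)$, by \eqref{parC}.

\emph{The perturbation.} We take $W=\sum_{j=0}^JW_j$, where
\begin{gather*}
W_0=\Delta z_0,\qquad W_j=w_j+z_j,\qquad w_j=2a_jg_j(1+b_j)\cos y_j,\qquad z_J=0,\\
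u_0=TW_0,\qquad u_j=\tilde TW_j\quad(j\ge1).
\end{gather*}
The $w_j$ are the Nash waves and the $z_j$ are the Newton correctors. With $\mathsf Q_k=\Delta^{-1}Q_{\xi_1^k}(\na)$, we take $b_1=(\mathsf Q_k\mathsf b)\circ\Phi_0$ on the slot $(k,\iota)$, where $\mathsf b=\mathsf b(x)$ is one function for each $0$-slot.

The unknown is $U=(\mathsf b,b_2,\dots,b_J,z_0,\dots,z_{J-1},\chi_1,\dots,\chi_J)$. It ranges over the linear space defined by the following requirements.
\begin{itemize}
\item All entries are real, $z_j$ has band $j$, and $\chi_j$ has bands less than $j$.
\item $b_j$ has band $j-1$, and $Db_j=0$ on each $j$-slot.
\item In case (P), $\chi_1=0$, and all band-$1$ coefficients are supported in the support of $h\circ\Phi_0$.
\end{itemize}
We say that $U$ has \emph{relative size $\vartheta$} if
\begin{equation}\label{size}
\mathsf b,\,b_j=\OO(\vartheta/M),\quad z_0=\OO(\vartheta E_1\tau_1),\quad z_j=\OO(\vartheta a_j\mu_j\tau_{j+1}),\quad\chi_j^{(l)}=\OO(\vartheta X_{j,l}).
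\end{equation}
Here $X_{j,l}=\rho\la_j/\la_l$ in case (C), and $X_{2,l}=K^{-12}\la_2/\La$ in case (P).

Let $U$ have relative size $1$. By induction on $j$, \eqref{tilt} holds, with error $\OO(\rho\la_j)$ in case (C). By \eqref{p1}, we have $z_0=\OO(A\La^{-2})$, $u_0=\OO(S/\La)$, and $z_j=\OO(M^{-2}a_j)$ for $j\ge1$. Lemma \ref{bimicro}, applied to $W_j$, gives
\begin{equation}\label{Sigma}
\Sigma_j=E_jg_j^2(1+2b_j)\na m(\xi_j)+\OO(M^{-2}E_j).
\end{equation}

\subsection{The equations for the unknowns}
We want the function $\varphi_j$ to have material derivative $-\Omega_j$ along $v$, where
\begin{align*}
\text{(C)}\qquad&\Omega_j=V_j\cdot\na\varphi_j,\qquad V_j=u_0+\sum_{1\le i<j-s_0}u_i;\\
\text{(P)}\qquad&\Omega_1=0,\qquad\Omega_2=(u_0+u_1)\cdot\na\varphi_2+m(\na\psi_2)\cdot\na W_1 .
\end{align*}
By the chain rule and induction on $j$, this follows from
\begin{equation}\label{eqchi}
D\chi_j=\Gamma_j,\qquad\text{where }\Gamma_j=-\Omega_j+\sum_{l<j}\Omega_l\pa_{y_l}\chi_j .
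\end{equation}
Write $u_{<j}=\sum_{0\le i<j}u_i$, and similarly $W_{<j}$. Define
\begin{align*}
F_0&=\mathcal B(\theta,\Delta z_0)-v\cdot\na z_0+\tfrac12\mathcal B(W_0,\Delta z_0),\\
F_j&=-\sum_{l\le j}\Omega_l\pa_{y_l}W_j+u_{<j}\cdot\na W_j+u_j\cdot\na(\theta+W_{<j})+(u_j\cdot\na W_j)^{(j)}\qquad(j\ge1).
\end{align*}
Each $F_j$ has band $j$. By Lemma \ref{slow}(iii), $F_0=\OO(M^{-2}E_1)$. If \eqref{eqchi} holds up to negligible errors, then up to negligible errors
\begin{equation}\label{resid}
\mathcal F(\theta+W)=\Delta(r+Dz_0+F_0)+\sum_{j=1}^J\big(Dz_j+Dw_j+F_j+\na^2:\Sigma_j\big).
\end{equation}

We ask that the bands $0,\dots,J-1$ of the right side vanish. Keeping only the leading terms on the left, we write these conditions as
\begin{align}
Dz_0+E_1g(t/\tau_1)^2\big(\mathsf Q_k[h^2(1+2\mathsf Q_k\mathsf b)]\big)\circ\Phi_0&=G_0,\label{eq0}\\
Dz_j+2E_{j+1}\la_j^2Q_{\xi_{j+1}}(\xi_j)\,g_{j+1}^2\,\pa_{y_j}^2b_{j+1}&=G_j\qquad(1\le j<J).\label{eqj}
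\end{align}
Here $G_j$ collects the remaining terms. In \eqref{eq0} we have removed a Laplacian, so we may subtract the spatial mean from $G_0$, and we do so. By \eqref{Sigma}, \eqref{grad}, \eqref{p1}, \eqref{p2} and Lemma \ref{slow},
\begin{equation}\label{G}
G_0=-r+\OO(M^{-2}E_1),\qquad G_j=-2a_j(Dg_j)\cos y_j-F_j+\OO(a_j\mu_j/M).
\end{equation}
Indeed, $Dw_j=2a_j(Dg_j)(1+b_j)\cos y_j$. The errors in \eqref{Sigma} and the tensors $\Sigma_i$ with $i\ge j+2$ contribute $\OO(M^{-2}\la_j^2E_{j+1})=\OO(a_j\mu_j/M)$ to band $j$.

\subsection{The linear problems}\label{linear}
Regard $\Gamma_j$ and $G_j$ as given. We solve \eqref{eqchi} with $\chi_j=0$ at the start of each $j$-slot. This multiplies sizes by $\tau_j$.

We solve \eqref{eqj} with $z_j=0$ at \emph{both} ends of each $(j+1)$-slot. Along a trajectory of $v$, the coefficients of $b_{j+1}$ are constant. The boundary conditions therefore say that $2E_{j+1}\la_j^2Q_{\xi_{j+1}}(\xi_j)\pa_{y_j}^2b_{j+1}$ is the average of $G_j$ along the trajectory. Since $\pa_{y_j}^2$ is invertible on band $j$, this determines $b_{j+1}$ and then $z_j$. If $G_j=\OO(\vartheta a_j\mu_j)$, then both have relative size $\vartheta$, by \eqref{p2}.

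We solve \eqref{eq0} with $z_0=0$ at both ends of each $0$-slot. Since $h_1^2+h_2^2=1$, the integral of its second term along trajectories is $2E_1\tau_1\sum_k\mathsf Q_k^2\mathsf b$. By ellipticity, $\sum_k\mathsf Q_k^2$ is inverted on mean-zero functions by a multiplier of degree $0$. This determines a mean-zero $\mathsf b$ and then $z_0$, as affine functions of $G_0$. For $G_0=0$ the solution has relative size $1$. A change $\OO(\vartheta E_1/M)$ in $G_0$ changes it by relative size $\vartheta$.

Let $\Psi(U)$ be the solution of these linear problems when $\Gamma_j$ and $G_j$ are computed from $U$. The map $\Psi$ is polynomial, of degree independent of $\La$. It preserves the support condition in case (P), because every band-$1$ term contains a factor supported in the transported slabs.

Let $U_*$ be the solution for $\Gamma_j=0$, $G_0=-r$ and $G_j=-2a_j(Dg_j)\cos y_j$. It has relative size $1$.

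\section{The Nash step}
\subsection{Estimates on the interactions}
The orthogonality built into pairs and chains is used in the following lemma.

\begin{lem}\label{key}
If $U$ has relative size $1$, then for $1\le j\le J$,
\[
\Gamma_j^{(l)}=\OO(\mu_jX_{j,l}/M),\qquad F_j=\OO(a_j\mu_j/M).
\]
In case \emph{(P)}, $\Gamma_1=0$.
\end{lem}
\begin{proof}[Proof in case \emph{(C)}]
\textbf{Step 1.} Velocities and phases. Apply Lemma \ref{micro}(ii) to each term of $W_i$, $i\ge1$, with $\vartheta=\rho$ and
\[
\mathbf k=\sum_ln_l\la_l\xi_l=n_i\la_i\Big(\xi_i+\sum_{s\ge1}K^{-s}\frac{n_{i-s}}{n_i}\xi_{i-s}\Big).
\]
By \eqref{chain} and $H_s\le p$,
\[
u_i\cdot\na\varphi_l,\ \ u_i\cdot\na\psi_l=\OO(S_iK^{s-H_s}),\qquad s=l-i .
\]
Inserting the definition of $H_s$ and using \eqref{parC}, we obtain
\begin{align}
u_i\cdot\na\varphi_l&=\OO\Big(\frac{a_i}{a_l}\,\frac{\mu_i}M\Big)&&(l\le i),\label{a}\\
u_i\cdot\na\varphi_l&=\OO(\mu_l/M)&&(i<l\le i+s_0),\label{b}\\
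u_i\cdot\na\psi_l&=\OO(\mu_lX_{l,i}/M),\qquad S_i\le\mu_l/M&&(l>i+s_0).\label{c}
\end{align}

\textbf{Step 2.} Estimate for $\Gamma_j$. We have
\[
\Gamma_j=-V_j\cdot\na\psi_j-V_j\cdot\na_x\chi_j-\sum_{l<j}\big((V_j-V_l)\cdot\na\varphi_l\big)\pa_{y_l}\chi_j .
\]
The first term is controlled by \eqref{c}, and by $S\le\rho\mu_1/M$ for the contribution of $u_0$.

In the other two terms, consider the interaction of $u_i$ with $\chi_j^{(n)}$. If $i>n$, it has band $i$ and size $(S_i/\la_i)\la_nX_{j,n}=S_iX_{j,i}$, which suffices by \eqref{c}.

If $i\le n$, it has bands at most $n$ and size $\mu_jX_{j,n}/M$. For the $\na_x$ term this follows from $S,S_i\le\mu_j/M$. For the sum it follows from \eqref{a} and \eqref{b}, since $V_j-V_l$ contains only indices $i\ge l-s_0$. This bound suffices because $X_{j,n}$ decreases with $n$.

\textbf{Step 3.} Estimate for $F_j$. The first two terms of $F_j$ equal
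\[
u_{<j}\cdot\na_xW_j+\sum_{l\le j}\ \sum_{\max\{1,\,l-s_0\}\le i<j}(u_i\cdot\na\varphi_l)\,\pa_{y_l}W_j .
\]
The double sum is $\OO(a_j\mu_j/M)$ by \eqref{a} and \eqref{b}.

In the last two terms of $F_j$, the derivatives of the phases produce $(u_j\cdot\na\varphi_l)\pa_{y_l}W_i$ with $l\le i\le j$. These are $\OO(a_j\mu_j/M)$ by \eqref{a}, since $a_i\le a_l$.

All remaining terms contain $\na_x$, and they are $\OO(a_jS+a_jS_jK^{-j_0})$. By \eqref{parC} this is $\OO(a_j\mu_j/M)$.
\end{proof}

\begin{proof}[Proof in case \emph{(P)}]
We measure frequencies, amplitudes and rates in units of $\La$, $A$ and $S$, and use \eqref{parP}.

\textbf{Step 1.} The first wave. We have $u_0=\OO(K^{-9})$. Apply Lemma \ref{micro}(ii) with $\mathbf k=n_1\na\psi_1$. It gives
\[
u_1=m(\na\psi_1)\tilde W_1+\OO(K^{-9}),
\]
where $\tilde W_1=\OO(1)$ is a scalar expansion whose coefficients are supported in the support of $h\circ\Phi_0$. Since $m(\na\psi_1)\cdot\na\psi_1=0$, it follows that $(u_0+u_1)\cdot\na\varphi_1=\OO(1)$. Thus $(u_0+u_1)\cdot\na$ does not increase the size of expansions in $y_1$. In particular $F_1=\OO(1)$, whereas $a_1\mu_1/M=M$.

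\textbf{Step 2.} The second phase. Here $\Gamma_2=-\Omega_2$, $X_{2,l}=K^4M^3$, and the required bound is $K^{10}M^3$. By Step 1 and \eqref{first},
\[
(u_0+u_1)\cdot\na\psi_2=\OO\big(\la_2(K^{-9}+\tau_2)\big)=\OO(K^{10}M^2).
\]
Also $(u_0+u_1)\cdot\na\chi_2=\OO(K^4M^3)$ and $m(\na\psi_2)\cdot\na W_1=\OO(K^9)$.

\textbf{Step 3.} The second wave. Write $W_2=fe^{iy_2}+\text{c.c.}$ and $u_2=iVe^{iy_2}+\text{c.c.}$ We have $\na\chi_2=\OO(K^{-3}\la_2)$ and $\la_1\le K^{-3}\la_2$. So Lemma \ref{micro}(ii), with $\mathbf k=\na\psi_2$, gives
\begin{equation}\label{V}
V=m(\na\psi_2)f+\OO(a_2K^{-3}).
\end{equation}
Consequently,
\begin{align*}
-\Omega_2\pa_{y_2}W_2+u_{<2}\cdot\na W_2&=-\big(m(\na\psi_2)\cdot\na W_1\big)\pa_{y_2}W_2+\OO(a_2),\\
u_2\cdot\na(\theta+W_{<2})&=\big(m(\na\psi_2)\cdot\na W_1\big)\pa_{y_2}W_2+\OO(a_2K^6),
\end{align*}
and the leading terms cancel.

Finally, $\div V+iV\cdot\na\varphi_2$ is negligible. So, up to a negligible error,
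\[
(u_2\cdot\na W_2)^{(2)}=i(V\cdot\na f-f\div V)e^{2iy_2}+\text{c.c.}
\]
The first term of \eqref{V} contributes $-f^2\div m(\na\psi_2)=\OO(a_2^2)$ to the bracket, and the second contributes $\OO(a_2^2K^6)$. Altogether $F_2=\OO(a_2K^6)=\OO(a_2\mu_2/M)$.
\end{proof}

\subsection{Estimates for the new error}\label{end}
\begin{proof}[Proof of Proposition \ref{main}]
\textbf{Step 1.} An approximate fixed point. By Lemma \ref{key}, \eqref{G} and Section \ref{linear}, $\Psi(U)-U_*$ has relative size $M^{-1}$ whenever $U$ has relative size $1$.

Let $U,U'$ have relative size $1$, and let $U-U'$ have relative size $\vartheta\le1$. The map
\[
s\mapsto\Psi\big(U'+s(U-U')/\vartheta\big)-U_*
\]
is a polynomial of bounded degree. Its value at each fixed integer has relative size $M^{-1}$, so by interpolation its coefficients do too. Comparing $s=\vartheta$ with $s=0$ shows that $\Psi(U)-\Psi(U')$ has relative size $\vartheta/M$.

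It follows that the iterates $U_n=\Psi^n(U_*)$ have relative size $1$, and that $U_n-U_{n-1}$ has relative size $M^{-n}$. The same interpolation shows that $\Gamma_j$ and $G_j$ differ negligibly at $U_n$ and $U_{n-1}$. Take $U=U_n$ with $n$ large and fixed. Then \eqref{eqchi}, \eqref{eq0} and \eqref{eqj} hold up to negligible errors, and the boundary conditions hold exactly. By \eqref{resid},
\begin{equation}\label{final}
\mathcal F(\theta+W)=Dw_J+F_J+O(\La^{-100}).
\end{equation}

\textbf{Step 2.} Continuity in time. The phase $\varphi_j$ and the coefficients of $b_j$ can jump only at endpoints of $j$-slots. At those times $w_i$ and $z_i$ vanish for all $i\ge j$. Hence $W$ is Lipschitz in time. It vanishes at the endpoints of all $0$-slots, in particular at $t=0$ and $t=\bar t$.

\textbf{Step 3.} The inductive bounds. Let $\Pi$ be the Fourier projection onto $0<|\xi|\le\La_+/2$, and set $\theta_+=\theta+\Pi W$.

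For $j\ge1$, both $W_j$ and $\pa_tW_j$ are given by band-$j$ expansions of size $\La^C$. The functions $W_0$ and $\pa_tW_0$ are slow and have mean zero. Since $\La_+=M\la_J$, Lemma \ref{micro}(i) shows that $(1-\Pi)W$ and its time derivative are smaller than every power of $\La^{-1}$ in $C^3_x$. So \eqref{final} holds with $\theta_+$ in place of $\theta+W$.

The expansion $Dw_J+F_J$ has band $J$ and size $a_J\mu_J$. By its spectral localization and \eqref{p3},
\[
\|\Delta^{-1}\mathcal F(\theta_+)\|_0\lesssim a_J\mu_J\la_J^{-2}+\La^{-100}\lesssim M^{-1}R(\La_+).
\]
Moreover $\|\Pi W\|_0\lesssim A$ and
\[
[\theta_+]_\omega\lesssim A\La^\omega+\max_ja_j\la_j^\omega\lesssim M^{-\omega}\La_+^{\omega-\alpha_0}.
\]
Since $M$ is a fixed positive power of $\La$, it absorbs all constants and logarithms once $\La_0$ is large.
\end{proof}

\appendix
\section{The conservation laws}\label{app}
\emph{The $L^2$ norm.} Let $\theta\in C^0_tC^\alpha_x$ be a weak solution. We may assume $\beta<\alpha<\omega$. If $P$ is a smooth radial cutoff to frequencies $\le\la$, then
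\[
\frac12\frac d{dt}\|P\theta\|_{L^2}^2=\int\theta\,u\cdot\na P^2\theta .
\]
Split $u=u_<+u_>$ at frequency $\la/100$. The contribution of $u_<$ equals $\frac12\int\theta\,[u_<\cdot\na,P^2]\theta$. It involves only frequencies of $\theta$ comparable to $\la$, so it is $O(\|\na u_<\|_0\la^{-2\alpha})$.

For $u_>$, split the first factor $\theta$ at frequency $\la/1000$. The high part contributes $O(\la^{1-\alpha}\sum_{\nu\ge c\la}\nu^{\delta-2\alpha})$, where the sum is dyadic. In the low part, move the derivative onto that factor; the other two factors then have frequencies comparable to $\la$. All three contributions are $O(\la^{1+\delta-3\alpha})$, which tends to zero as $\la\to\infty$.

\emph{The Hamiltonian.} Let $\delta=0$ and $m=\bar m\mathsf J\xi$, and let $\theta\in C^0_tC^\alpha_x$ be a weak solution with $\alpha>0$. Then $\psi=\bar m(-i\na)\theta\in C^0_tC^1_x$ and $u=\mathsf J\na\psi$. As in \cite{IV},
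\[
\frac12\frac d{dt}\int P\theta\,P\psi=\int\theta\,u\cdot\na P^2\psi\longrightarrow\int\theta\,\mathsf J\na\psi\cdot\na\psi=0 .
\]
If $\bar m\not\equiv0$, some smooth mean-zero state has $\int\theta\psi\ne0$, and it cannot be joined to $0$. If $\bar m\equiv0$, all solutions are stationary. In either case $m$ is not $\alpha$-flexible.

\begin{thebibliography}{99}
\bibitem{AW} I. Akramov and E. Wiedemann, Renormalization of active scalar equations, \emph{Nonlinear Anal.} 179 (2019), 254--269.
\bibitem{BJN} E. Bru\`e, R. Jin and Q.-H. Nguyen, Flexibility for the SQG equation with an $L^{4/3+}$ active scalar, arXiv:2608.16641.
\bibitem{BSV} T. Buckmaster, S. Shkoller and V. Vicol, Nonuniqueness of weak solutions to the SQG equation, \emph{Comm. Pure Appl. Math.} 72 (2019).
\bibitem{CL} A. Cheskidov and X. Luo, Sharp nonuniqueness for the Navier--Stokes equations, \emph{Invent. Math.} 229 (2022).
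\bibitem{CET} P. Constantin, W. E and E. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994).
\bibitem{DGR} M. Dai, V. Giri and R.-O. Radu, An Onsager-type theorem for SQG, arXiv:2407.02582.
\bibitem{GR} V. Giri and R.-O. Radu, The Onsager conjecture in 2D: a Newton--Nash iteration, \emph{Invent. Math.} 238 (2024).
\bibitem{IL} P. Isett and S. Looi, A proof of Onsager's conjecture for the SQG equation, arXiv:2407.02578.
\bibitem{IM} P. Isett and A. Ma, A direct approach to nonuniqueness and failure of compactness for the SQG equation, \emph{Nonlinearity} 34 (2021).
\bibitem{IV} P. Isett and V. Vicol, H\"older continuous solutions of active scalar equations, \emph{Ann. PDE} 1 (2015).
\bibitem{K} A. K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity, \emph{Ark. Mat.} 16 (1978).
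\bibitem{Z} X. Zhao, An Onsager-type theorem for general 2D active scalar equations, arXiv:2412.11094.
\bibitem{H} Hamiltonian loss for inviscid SQG in $L^p$ with $p<3$, preprint, arXiv:2612.34843.
\end{thebibliography}
\end{document}
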